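\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate,fullpage,hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{theorem}[lemma]{Theorem}

\newcommand{\dE}{\mathbb{E}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\dC}{\mathbb{C}}
\newcommand{\dZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\IND}{\mathbf{1}}
\newcommand{\veps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\RE}{Re}

\title{Strong convergence of random permutation matrices\\ by counting colorings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
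Consider finitely many independent random permutations of $n$ points, each of which is a
uniform permutation or a uniform perfect matching. Bordenave and Collins proved that the
non-trivial spectrum of any self-adjoint linear combination of these permutations, with
matrix coefficients, converges in probability to the spectrum of the corresponding operator
on a tree. We give a short new proof of this theorem, which contains Friedman's Theorem on
random regular graphs and its extension to random lifts.

The proof uses neither high moments nor an expansion in $1/n$. A first moment count of
colorings bounds the entropy of every random field on the graph. A Gaussian field attains this
bound, and shifting it along a delocalized outlier would make it exceed the bound. Localized
outliers are excluded because small sets of vertices span few edges.
\end{abstract}

\section{Introduction}

\subsection{Permutations with matrix weights}

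Fix positive integers $r,d$ and an involution $i \mapsto i^*$ of $[d] = \{1,\ldots,d\}$.
A tuple $\sigma = (\sigma_1,\ldots,\sigma_d)$ of permutations of a countable set $X$ is
{\em symmetric} if $\sigma_{i^*} = \sigma_i^{-1}$ for all $i$, and $\sigma_i$ has no fixed point when
$i = i^*$. Let $S_i$ be the unitary operator on $\ell^2(X)$ given by
$(S_i f)(x) = f(\sigma_i x)$. For matrices $a_0,\ldots,a_d \in M_r(\dC)$ satisfying
\begin{equation}\label{eq:sym}
a_0^* = a_0 \quad\hbox{and}\quad a_i^* = a_{i^*} \quad\hbox{for all } i \in [d],
\end{equation}
we consider the self-adjoint operator
\begin{equation}\label{eq:defA}
A = a_0 \otimes 1 + \sum_{i=1}^d a_i \otimes S_i .
\end{equation}
It acts on $\dC^r \otimes \ell^2(X)$, whose elements we view as functions $f : X \to \dC^r$.
When $X = [n]$, the operator $A$ preserves the $r$-dimensional space of constant functions and
its orthogonal complement
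$$
H_0 = \Big\{ f : \sum_x f(x) = 0 \Big\}.
$$
Our subject is the spectrum of the restriction $A_{|H_0}$ in the following model, which is the
one of \cite{BC}.

\begin{definition}[Symmetric random permutations]
Take $X = [n]$ and, independently for each orbit $\{i,i^*\}$, let
$\sigma_i = \sigma_{i^*}^{-1}$ be a uniform permutation if $i \ne i^*$, and a uniform matching
(involution without fixed point) if $i = i^*$. If the second case occurs, $n$ is restricted to
even integers.
\end{definition}

\subsection{Large $n$ limit and main result}

Let $X_\star$ be the group with generators $g_1,\ldots,g_d$ and relations $g_i g_{i^*} = o$,
where $o$ is the unit. It is a free product of copies of $\dZ$ and $\dZ_2$, and its Cayley graph
is the $d$-regular tree. With $\lambda$ the left regular representation, set
$$
A_\star = a_0 \otimes 1 + \sum_{i=1}^d a_i \otimes \lambda(g_i).
$$
This is the operator \eqref{eq:defA} for $X = X_\star$ and $\sigma_i x = g_i^{-1} x$. We write
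$\sigma(T)$ for the spectrum of a self-adjoint operator $T$, and $s(T) = \max \sigma(T)$.
The purpose of this paper is to give a new proof of the two following results.

\begin{theorem}[Bordenave and Collins \cite{BC}]\label{th:main}
Let $a_0,\ldots,a_d$ satisfy \eqref{eq:sym} and let $A$ be built from symmetric random
permutations. Then $\sigma(A_{|H_0})$ tends to $\sigma(A_\star)$ in Hausdorff distance, in
probability as $n \to \infty$. Consequently $s(A_{|H_0}) \to s(A_\star)$ in probability.
\end{theorem}

By a {\em polynomial} we mean a finite formal sum $P = \sum_{g \in X_\star} p_g\, g$ whose
coefficients are complex matrices of a common size. Its adjoint is $P^* = \sum p_g^*\, g^{-1}$,
and for a unitary representation $\rho$ of $X_\star$ we set
$\rho(P) = \sum p_g \otimes \rho(g)$. Let $\rho_n$ be the representation which sends $g_i$ to the
restriction of $S_i$ to the functions of sum zero. Thus $A_{|H_0} = \rho_n(P)$ and
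$A_\star = \lambda(P)$ for $P = a_0 o + \sum_i a_i g_i$.

\begin{theorem}[Strong asymptotic freeness, \cite{BC}]\label{th:strong}
For symmetric random permutations and every polynomial $P$ with square coefficients,
$\frac1n \tr \rho_n(P) \to \tr p_o$ and $\|\rho_n(P)\| \to \|\lambda(P)\|$ in probability.
\end{theorem}

\subsection{Random graphs and earlier proofs}

For $r = 1$, $a_0 = 0$ and $a_i = 1$, the matrix $A$ is the adjacency matrix of a random
$d$-regular graph. Theorem \ref{th:main} then gives Friedman's Theorem \cite{F08}: for $d \geq 3$,
the non-trivial eigenvalues are at most $2\sqrt{d-1} + o(1)$ in absolute value. When the $a_i$
are matrix units, $A$ is the adjacency matrix of a random lift of a fixed graph, and the theorem
answers a conjecture of \cite{F03}.

The proof in \cite{BC} builds on Bordenave \cite{B20}. It passes to a family of matrix-valued
non-backtracking operators, removes the tangles, and estimates traces of powers much larger than
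$\log n$ by counting paths. The simplest earlier proof that we know is the polynomial method of
Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV}, see also the survey \cite{vH}. There, one
shows that expected traces are rational in $1/n$ with controlled degrees, and bounds the remainder
of their expansion by the Markov brothers' inequality. One then extends the expansion to smooth test
functions, computes the term of order $1/n$, and locates the support of the Schwartz distribution
which this term defines.

None of these steps appears below. Randomness enters only through three first moment bounds
(Section \ref{sec:random}), which do not involve the weights $a_i$, and traces are needed only to
leading order. The rest of the proof consists of two identities for the resolvent on the tree and
a Taylor expansion of the entropy of a shifted Gaussian vector. Permutations and matchings are
handled together, and matrix weights are no harder than the case of Friedman's Theorem. In
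exchange, the argument is qualitative. It does not give the rates of \cite{CGTV}, nor the extension
to tensor products $S_i \otimes S_i$ which is also proved in \cite{BC}.

\subsection{Entropy inequalities}

The count of colorings that we use is known as the edge-vertex entropy inequality. It goes back to
Bollob\'as \cite{Bol} and to Bowen's $f$-invariant \cite{Bow}; see also \cite{BS18,BBS}. Two
earlier works are close to ours. Backhausz and Szegedy \cite{BS19} combine entropy inequalities,
Gaussian smoothing and de Bruijn's identity to prove that the almost eigenvectors of random regular
graphs are Gaussian. They take the location of the eigenvalues from Friedman's Theorem. Austin
\cite{Aus} gives an entropy proof of the theorem of Collins and Male \cite{CM} on Haar unitary
matrices. His work features edge-vertex combinations of log-determinants, Fuglede--Kadison
determinants, and small perturbations of the regular character, all of which have counterparts here.
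For permutations, the law is not unitarily invariant, the constant vector is a true outlier, and
localized outliers may occur with polynomially small probability. To our knowledge, the derivation of
Theorem \ref{th:main}, or of Friedman's Theorem, from the edge-vertex inequality is new.

\subsection{Outline}

Section \ref{sec:lower} proves the easy half of Theorem \ref{th:main}: every point of
$\sigma(A_\star)$ is close to $\sigma(A_{|H_0})$. Section \ref{sec:ev} establishes the two identities
on the tree and reduces Theorem \ref{th:main} to Theorem \ref{th:edge}, a deterministic bound on
$s(A_{|H_0})$. This bound is the heart of the paper and is proved in Section \ref{sec:edge}.
Section \ref{sec:random} checks its hypotheses for random permutations. Section \ref{sec:lin}
contains the linearization trick and the proof of Theorem \ref{th:strong}. Apart from the textbook
facts listed in Subsection \ref{subsec:entropy}, the paper is self-contained.

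\paragraph{Notation}
We write $|\cdot|$ for the Euclidean norm on $\dC^r$ and $\dC^{2r}$, and $T_{xy} \in M_r(\dC)$ for the
blocks of an operator $T$ on $\dC^r \otimes \ell^2(X)$. The index $i = 0$ will refer to a vertex and
the indices $i \in [d]$ to edges. For a function $f$ on $X$, $x \in X$, $i \in [d]$ and
$y = \sigma_i x$, we set
$$
f[x,0] = f(x), \qquad f[x,i] = (f(x),f(y)), \qquad T[x,0] = T_{xx}, \qquad
T[x,i] = \begin{pmatrix} T_{xx} & T_{xy} \\ T_{yx} & T_{yy}\end{pmatrix}.
$$
If $X = [n]$, the {\em empirical laws} of $f$ are $L_i(f) = \frac1n \sum_x \delta_{f[x,i]}$,
$0 \leq i \leq d$. For $i \geq 1$, both marginals of $L_i(f)$ equal $L_0(f)$. Vertices and edges will
always be combined with the coefficients
\begin{equation}\label{eq:beta}
\beta_0 = 1-d, \qquad \beta_1 = \cdots = \beta_d = \tfrac12, \qquad\hbox{so that}\qquad
\beta_0 + 2\sum_{i=1}^d \beta_i = 1.
\end{equation}
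A {\em sequence} $(\sigma^{(n)})$ is a deterministic choice of a symmetric tuple on $[n]$ for each $n$
in some infinite set of integers. Limits are taken along this set, and the dependence of $A$ and
$\sigma_i$ on $n$ is left implicit.

\section{Approximation of the spectrum of $A_\star$}
\label{sec:lower}

A word $(i_1,\ldots,i_\ell) \in [d]^\ell$ is {\em reduced} if $i_{t+1} \ne i_t^*$ for all $t$.
A sequence $(\sigma^{(n)})$ is {\em locally tree-like} if, for every non-empty reduced word,
$\sigma_{i_\ell}\cdots\sigma_{i_1}$ has $o(n)$ fixed points. The content of this section is standard.

\begin{lemma}\label{le:local}
Along a locally tree-like sequence, for every continuous $\varphi : \dR \to \dR$ and $0 \leq i \leq d$,
$$
\frac1n \sum_{x} \big\| \varphi(A)[x,i] - \varphi(A_\star)[o,i] \big\| \to 0 .
$$
In particular, $\frac1n \tr \varphi(A) \to \tr \varphi(A_\star)_{oo}$.
\end{lemma}

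\begin{proof}
The norms of $A$ and $A_\star$ are at most $\sum_{i=0}^d \|a_i\|$, so by the Weierstrass Theorem we may
assume that $\varphi$ is a polynomial function, of degree $\ell$ say. Then $\varphi(A)_{yz}$ is determined
by the set of words of length at most $\ell$ which send $y$ to $z$. Hence the term indexed by $x$ vanishes
unless $x$ is fixed by a non-empty reduced word of length at most $\ell+2$. There remain $o(n)$ bounded terms.
\end{proof}

The operator $A_\star$ commutes with right translations, and so does $T = \varphi(A_\star)$, that is,
$T_{xg,yg} = T_{xy}$. A positive semi-definite operator with zero diagonal is zero. Therefore, for any
$T$ commuting with right translations,
\begin{equation}\label{eq:faithful}
T \geq 0 \hbox{ and } T \ne 0 \quad \Longrightarrow \quad \tr T_{oo} > 0.
\end{equation}

\begin{proposition}\label{prop:lower}
Along a locally tree-like sequence, for every $\veps > 0$ and all large $n$, we have
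$\sigma(A_\star) \subset \sigma(A_{|H_0}) + [-\veps,\veps]$.
\end{proposition}

\begin{proof}
Let $z \in \sigma(A_\star)$ and $\varphi(t) = \max(0, 1 - 2|t-z|/\veps)$. By Lemma \ref{le:local} and
\eqref{eq:faithful}, $\tr \varphi(A) \to \infty$. The constant functions contribute at most $r$ to this
trace, so $A_{|H_0}$ eventually has an eigenvalue within $\veps/2$ of $z$. Apply this to each point of a
finite $\veps/2$-net of $\sigma(A_\star)$.
\end{proof}

\section{Edge-vertex formulas}
\label{sec:ev}

\subsection{Quadratic forms and determinants}

Fix a real number $\mu > s(A_\star)$. For a symmetric tuple on any set $X$, define
$$
Q(f) = \langle f, (\mu - A) f \rangle .
$$
We write $Q_\star$ for this form on the tree, where it is positive definite. Our task is to show that on
$[n]$ it is almost non-negative on $H_0$. Let $G = (\mu - A_\star)^{-1}$ and, for $0 \leq i \leq d$,
$$
G_i = G[o,i], \qquad q_i(u) = \langle u, G_i^{-1} u \rangle .
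$$
The matrices $G_i$ are positive definite, being compressions of $G$. The form $q_0$ is defined on
$\dC^r$, and $q_1,\ldots,q_d$ on $\dC^{2r}$. The next two lemmas are consequences of the classical
recursion for resolvents on trees, and are related to the weighted Ihara--Bass formulas of \cite{WF,BC}.

\begin{lemma}\label{le:quad}
For every symmetric tuple on a countable set $X$ and every $f \in \dC^r \otimes \ell^2(X)$,
\begin{equation}\label{eq:quad}
Q(f) = \sum_{i=0}^d \beta_i \sum_{x \in X} q_i(f[x,i]).
\end{equation}
Moreover, $q_i(u,u') \geq \max(q_0(u),q_0(u'))$ for all $i \in [d]$ and $u,u' \in \dC^r$.
\end{lemma}

\begin{proof}
We first show that, for $0 \leq i \leq d$,
\begin{equation}\label{eq:var}
q_i(u) = \min \{ Q_\star(f) : f[o,i] = u \}.
\end{equation}
Let $R$ be the map $f \mapsto f[o,i]$, so that $G_i = RGR^*$, and let $f_0 = GR^*G_i^{-1}u$. Then
$Rf_0 = u$ and $(\mu - A_\star)f_0 = R^*G_i^{-1}u$. Hence $Q_\star(f_0 + f_1) = q_i(u) + Q_\star(f_1)$
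whenever $Rf_1 = 0$, which gives \eqref{eq:var}. By translation invariance, $o$ may be replaced in
\eqref{eq:var} by any other vertex. Dropping a constraint lowers a minimum, so the last claim of the lemma follows.

The form $Q_\star(f)$ is the sum of a term $\langle f(x),(\mu-a_0)f(x)\rangle$ for each vertex $x$ and a
term $-2\RE\langle f(x), a_i f(\sigma_i x)\rangle$ for each edge $\{x,\sigma_i x\}$. Removing $o$ splits
the tree into $d$ branches. Consider the sum of the terms coming from the branch of $\sigma_i o$ and from
the edge joining it to $o$, and let $b_i(u) \leq 0$ be its infimum given $f(o) = u$. Distinct branches can be
optimized separately, so
\begin{equation}\label{eq:q0}
q_0(u) = \langle u,(\mu - a_0)u\rangle + \sum_{i=1}^d b_i(u).
\end{equation}
In particular $b_i(u) = O(|u|^2)$. Now prescribe $f$ at both $o$ and $\sigma_i o$. The branches which remain
free are those at $o$ with index other than $i$, and those at $\sigma_i o$ with index other than $i^*$. Thus
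$$
q_i(u,u') = \big(q_0(u) - b_i(u)\big) + \big(q_0(u') - b_{i^*}(u')\big) - 2\RE\langle u, a_i u'\rangle .
$$
Substitute $(u,u') = f[x,i]$ and sum over $(x,i) \in X \times [d]$. Since $(x,i) \mapsto (\sigma_i x,i^*)$ is a
bijection, the first two terms have the same sum, and
$$
\frac12 \sum_{x}\sum_{i=1}^d q_i(f[x,i]) = \sum_x \Big( d\, q_0(f(x)) - \sum_{i=1}^d b_i(f(x))
- \sum_{i=1}^d \RE \langle f(x), a_i f(\sigma_i x)\rangle \Big).
$$
By \eqref{eq:q0}, the right-hand side equals $(d-1)\sum_x q_0(f(x)) + Q(f)$.
\end{proof}

\begin{lemma}\label{le:det}
We have $\displaystyle \tr (\log G)_{oo} = \sum_{i=0}^d \beta_i \log\det G_i$.
\end{lemma}

\begin{proof}
As $\mu \to \infty$, $\mu G$ tends to the identity in norm, so by \eqref{eq:beta} both sides are
$-r\log\mu + o(1)$. It is enough to compare their derivatives in $\mu > s(A_\star)$. On the left, the
derivative is $-\tr G_{oo}$.

Let $f_k(x)$ be the $k$-th column of $G_{xo}$. For $g,h \in X_\star$, translation invariance gives
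$$
\sum_{k=1}^r \sum_x f_k(gx) f_k(hx)^* = \sum_x G_{g,x^{-1}} G_{x^{-1},h} = (G^2)_{gh}.
$$
Hence $\sum_{k,x} f_k[x,i] f_k[x,i]^* = G^2[o,i]$. Since $dG/d\mu = -G^2$, the derivative on the right is
$$
-\sum_{i=0}^d \beta_i \tr\big(G_i^{-1} G^2[o,i]\big) = -\sum_{k=1}^r \sum_{i=0}^d \beta_i \sum_x q_i(f_k[x,i])
= -\sum_{k=1}^r Q_\star(f_k) = -\tr G_{oo},
$$
where we have applied \eqref{eq:quad} on the tree and used $G(\mu - A_\star)G = G$.
\end{proof}

For example, in the setting of Friedman's Theorem write $\mu = \theta^{-1} + (d-1)\theta$ with
$0 < \theta < (d-1)^{-1/2}$. Then $q_0(u) = (\theta^{-1} - \theta)|u|^2$ and
$q_i(u,u') = \theta^{-1}(|u|^2 + |u'|^2) - 2\RE(\bar u u')$.

\subsection{Typical sequences}

A symmetric tuple on $[n]$ defines a $d$-regular multigraph, whose edges are the pairs
$\{(x,i),(\sigma_i x,i^*)\}$. The number of edges inside a set $U \subset [n]$ is
$$
\cE(U) = \tfrac12 \big| \{ (x,i) \in U \times [d] : \sigma_i x \in U \} \big| .
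$$
Let $\sH$ denote Shannon entropy. For a coloring $c : [n] \to [k]$, define
$$
\cB(c) = \sum_{i=0}^d \beta_i\, \sH(L_i(c)), \qquad\hbox{and set}\qquad
Z_k = \sum_{c : [n] \to [k]} e^{-n\cB(c)} .
$$

\begin{definition}\label{def:typical}
A sequence $(\sigma^{(n)})$ is {\em typical} if
\begin{enumerate}
\item[(T1)] it is locally tree-like;
\item[(T2)] for every $\veps > 0$ there is $\delta > 0$ such that, for all large $n$, every
$U \subset [n]$ with $|U| \leq \delta n$ satisfies $\cE(U) \leq (1+\veps)|U|$;
\item[(T3)] for every $k$, $Z_k \leq e^{o(n)}$.
\end{enumerate}
\end{definition}

Condition (T3) says that at most $e^{n\cB(c) + o(n)}$ colorings have the same empirical laws as $c$.
A subsequence of a typical sequence is typical. Everything we need about random permutations is
contained in the next statement, proved in Section \ref{sec:random}.

\begin{proposition}\label{prop:typical}
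For symmetric random permutations, let $(\Omega_n)$ be events such that $\limsup_n \dP(\Omega_n) > 0$.
Then there is a typical sequence such that $\sigma^{(n)} \in \Omega_n$ for each of its indices $n$.
\end{proposition}

Hence, {\em a quantity which tends to $0$ along every typical sequence tends to $0$ in probability}:
take for $\Omega_n$ the event that its absolute value exceeds $\veps$. Our central result is deterministic.

\begin{theorem}\label{th:edge}
Along a typical sequence, for every $r$ and all weights satisfying \eqref{eq:sym},
$$
\limsup_n s(A_{|H_0}) \leq s(A_\star).
$$
\end{theorem}

\subsection{Proof of Theorem \ref{th:main}}

By Proposition \ref{prop:typical}, it suffices to prove convergence along a typical sequence. Let
$\veps > 0$. Proposition \ref{prop:lower} gives one inclusion. For the other one, Theorem \ref{th:edge} and
the linearization trick (Lemma \ref{le:lin} below) show that every self-adjoint polynomial $P$ satisfies
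\begin{equation}\label{eq:upper}
\limsup_n s(\rho_n(P)) \leq s(\lambda(P)).
\end{equation}
Choose a real polynomial function $p$ which is within $\veps/3$ of $t \mapsto \mathrm{dist}(t,\sigma(A_\star))$
for $|t| \leq \sum_{i=0}^d \|a_i\|$. Then $s(p(A_\star)) \leq \veps/3$, so \eqref{eq:upper} gives
$s(p(A_{|H_0})) \leq 2\veps/3$ for large $n$. Every eigenvalue of $A_{|H_0}$ is then within $\veps$ of
$\sigma(A_\star)$. \qed

\section{Proof of Theorem \ref{th:edge}}
\label{sec:edge}

\subsection{Plan of the proof}

Throughout this section we fix a typical sequence and $\mu > s(A_\star)$. We split a vector of $H_0$ with
norm $\sqrt n$ into its large entries, which occupy a small set, and a bounded part. We show that $Q$ is
almost non-negative on each part.

For the large entries, this follows at once from Lemma \ref{le:quad} and (T2). For a bounded vector $v$, we
use (T3) to bound the entropy of any random field on $[n]$ by the edge-vertex combination of its local
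entropies. By Lemma \ref{le:det}, a Gaussian field whose covariance is locally $G$ achieves equality. We
shift this field by $tv$. Its entropy does not change, while, by Lemma \ref{le:quad}, the upper bound changes
by $t^2 Q(v) + O(nt^4)$. So $Q(v)/n$ cannot have a negative limit.

\begin{remark}
Kahn and Szemer\'edi \cite{FKS} also treat small and large contributions to a quadratic form separately, by a
union bound and by edge counts respectively. Their argument loses a constant factor. Here the Gaussian
field makes the union bound sharp, and the forms $q_i$ make the edge count sharp.
\end{remark}

\subsection{Vectors with small support}

\begin{proposition}\label{prop:sparse}
For every $\veps > 0$ there is $\delta > 0$ such that, for all large $n$, every $w : [n] \to \dC^r$ supported
on at most $\delta n$ points satisfies $Q(w) \geq -\veps \|G_0^{-1}\|\, \|w\|^2$.
\end{proposition}

\begin{proof}
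Take $\delta$ from (T2). As in the proof of Cheeger's inequality, we integrate over level sets. Let
$p(x) = q_0(w(x))$ and $U_t = \{x : p(x) > t\}$. By Lemma \ref{le:quad}, for $i \in [d]$,
$$
q_i(w[x,i]) \geq p(x) + p(\sigma_i x) - \min(p(x),p(\sigma_i x)).
$$
Inserting this in \eqref{eq:quad}, we get
$$
Q(w) \geq \sum_x p(x) - \frac12 \sum_x \sum_{i=1}^d \min(p(x),p(\sigma_i x))
= \int_0^\infty \big( |U_t| - \cE(U_t) \big)\, dt \geq -\veps \sum_x p(x).
$$
Finally, $\sum_x p(x) \leq \|G_0^{-1}\|\,\|w\|^2$.
\end{proof}

\subsection{Entropy of random fields}
\label{subsec:entropy}

We write $\sh$ for differential entropy and $\sD(\cdot\|\cdot)$ for relative entropy, and apply them to
random vectors as well as to their laws. Let $\cN(\Sigma)$ be the circularly symmetric complex Gaussian law with
covariance $\Sigma$. For $\Sigma > 0$, its density is $e^{-\langle u,\Sigma^{-1}u\rangle}/\det(\pi\Sigma)$ and its
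entropy is $\log\det(\pi e\Sigma)$. We call a law {\em regular} if it has a bounded density and a finite second
moment. If $Y$ is regular, then $\sh(Y)$ is finite and, from the definitions,
\begin{equation}\label{eq:hD}
\sh(Y) = \log\det(\pi\Sigma) + \dE\langle Y,\Sigma^{-1}Y\rangle - \sD(Y\,\|\,\cN(\Sigma)).
\end{equation}
We use three textbook facts.
\begin{enumerate}
\item[(F1)] Restricting two probability measures to a finite partition does not increase their relative
entropy. Along a refining sequence of finite partitions which generates the $\sigma$-field, the restricted
relative entropies converge to the relative entropy \cite[Chapter 2]{Pin}.
\item[(F2)] A real $L$-Lipschitz function of a standard Gaussian vector has variance at most $L^2$ (Poincar\'e
inequality, \cite[Theorem 3.20]{BLM}).
\item[(F3)] If $p$ is the empirical law of a word of length $n$ over $k$ letters, the number of such words
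with empirical law $p$ lies between $(n+1)^{-k}e^{n\sH(p)}$ and $e^{n\sH(p)}$ \cite[Theorem 11.1.3]{CT}.
\end{enumerate}

The first lemma is the continuous form of (T3).

\begin{lemma}\label{le:entropy}
Let $Y_n : [n] \to \dC^r$ be random, with a regular law on $\dC^{rn}$, and let $\nu_0,\ldots,\nu_d$ be regular
laws. Assume that $\frac1n \dE\|Y_n\|^2 \to \int |u|^2 d\nu_0$, and that $\int F\, dL_i(Y_n) \to \int F\, d\nu_i$ in
probability for all $0 \leq i \leq d$ and all bounded Lipschitz $F$. Then
$$
\limsup_n \frac1n \sh(Y_n) \leq \sum_{i=0}^d \beta_i\, \sh(\nu_i).
$$
\end{lemma}

\begin{proof}
Cut each real coordinate of $\dC^r$ into $2^j$ intervals of equal mass under the standard Gaussian law. This
partitions $\dC^r$ into $k = 2^{2rj}$ boxes of equal mass, which we regard as colors. For a law $\nu$ on
$(\dC^r)^m$, let $\sD(\nu)$ be its relative entropy with respect to the standard Gaussian law, and let $\sD_k(\nu)$
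be the same quantity after restriction to products of boxes. The $m$ colors of a sample from $\nu$ have
joint Shannon entropy $m\log k - \sD_k(\nu)$.

Let $c_n(x)$ be the color of $Y_n(x)$, and let $P_n$ be the law of the random coloring $c_n$. By Jensen's
inequality and (T3),
$$
\sH(P_n) - n\,\dE\cB(c_n) = \dE \log \frac{e^{-n\cB(c_n)}}{P_n(c_n)} \leq \log Z_k \leq o(n).
$$
Boundaries of boxes are Lebesgue-null, so $L_i(c_n)$ converges in probability to the law of the colors under
$\nu_i$. Since Shannon entropy on a finite set is continuous and bounded, \eqref{eq:beta} gives
$\dE\cB(c_n) \to \log k - \sum_i \beta_i \sD_k(\nu_i)$. By (F1), $\sH(P_n) \geq n\log k - \sD(Y_n)$. Therefore
$\liminf_n \frac1n \sD(Y_n) \geq \sum_i \beta_i \sD_k(\nu_i)$. Letting $j \to \infty$ and using (F1) again,
$$
\liminf_n \frac1n \sD(Y_n) \geq \sum_{i=0}^d \beta_i\, \sD(\nu_i).
$$
It remains to apply \eqref{eq:hD} with $\Sigma$ the identity. Set $\alpha = r\log\pi + \int |u|^2 d\nu_0$. Then
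$\frac1n(\sh(Y_n) + \sD(Y_n)) \to \alpha$ and $\sh(\nu_0) + \sD(\nu_0) = \alpha$. For $i \geq 1$, both marginals of
$\nu_i$ are $\nu_0$, so $\sh(\nu_i) + \sD(\nu_i) = 2\alpha$. By \eqref{eq:beta}, the terms in $\alpha$ cancel.
\end{proof}

The second lemma is a variant of de Bruijn's identity. Its assumption that $V$ is centered is what singles out $H_0$.

\begin{lemma}\label{le:shift}
Let $\zeta$ have law $\gamma = \cN(\Sigma)$ with $\Sigma > 0$, and let $V$ be bounded, centered and independent of
$\zeta$. With $q(u) = \langle u,\Sigma^{-1}u\rangle$, as $t \to 0$,
$$
\sh(\zeta + tV) = \log\det(\pi e\Sigma) + t^2\, \dE q(V) + O(t^4).
$$
\end{lemma}

\begin{proof}
Since $\dE q(\zeta + tV) = \dE q(\zeta) + t^2 \dE q(V)$, by \eqref{eq:hD} we must show that
$\sD(\zeta + tV\|\gamma) = O(t^4)$. The density of $\zeta + tV$ with respect to $\gamma$ is
$\psi(u) = \dE \exp(2t\RE\langle u,\Sigma^{-1}V\rangle - t^2 q(V))$. Let $V'$ be an independent copy of $V$. From
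Jensen's inequality and $\int e^{2\RE\langle u,\Sigma^{-1}z\rangle} d\gamma(u) = e^{q(z)}$, we find
$$
0 \leq \int \psi\log\psi\, d\gamma \leq \log \int \psi^2 d\gamma
= \log \dE \exp\big(2t^2 \RE\langle V,\Sigma^{-1}V'\rangle\big).
$$
The variable $\langle V,\Sigma^{-1}V'\rangle$ is bounded and centered, so the right-hand side is $O(t^4)$.
\end{proof}

\subsection{Bounded vectors}

\begin{proposition}\label{prop:bounded}
If $v_n \in H_0$ and $\sup_{n,x} |v_n(x)| < \infty$, then $\liminf_n Q(v_n)/n \geq 0$.
\end{proposition}

\begin{proof}
Pass to a subsequence along which $Q(v_n)/n$ tends to its lower limit and each $L_i(v_n)$ converges weakly, to
the law of a vector $V_i$ say. Each $V_i$ is bounded, and it is centered because $v_n \in H_0$. By \eqref{eq:quad},
\begin{equation}\label{eq:limQ}
\lim_n \frac1n Q(v_n) = \sum_{i=0}^d \beta_i\, \dE q_i(V_i).
\end{equation}

We do not know that $\mu - A$ is positive, so we truncate its inverse. The function
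$$
\varphi(z) = \frac{1}{\mu - \min(z,s(A_\star))}
$$
is continuous, positive and bounded on $\dR$, and $\varphi(A_\star) = G$. Fix $t > 0$, let $\xi_n$ be a standard
Gaussian vector of $\dC^{rn}$, and set
$$
Y_n = \varphi(A)^{1/2}\xi_n + t v_n .
$$
Let $\nu_i$ be the law of $\zeta_i + tV_i$, where $\zeta_i$ has law $\cN(G_i)$ and is independent of $V_i$.

We check the assumptions of Lemma \ref{le:entropy}. All these laws are regular, and by Lemma \ref{le:local},
$$
\frac1n \dE\|Y_n\|^2 = \frac1n \tr\varphi(A) + \frac{t^2}{n}\|v_n\|^2 \to \tr G_0 + t^2\dE|V_0|^2 = \int |u|^2 d\nu_0 .
$$
Let $F$ be bounded and Lipschitz. The vector $Y_n[x,i]$ is Gaussian, with mean $tv_n[x,i]$ and covariance
$\varphi(A)[x,i]$. The integral of $F$ against a Gaussian law is a uniformly continuous function of its mean and
covariance on bounded sets. Hence Lemma \ref{le:local} and the convergence of $L_i(v_n)$ show that the expectation of
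$\frac1n\sum_x F(Y_n[x,i])$ tends to $\int F\,d\nu_i$. By the Cauchy--Schwarz inequality, this average is an
$O(n^{-1/2})$-Lipschitz function of $\xi_n$, so its variance tends to $0$ by (F2). Thus Lemma \ref{le:entropy} applies.

Entropy is invariant under translations, so $\sh(Y_n) = \log\det(\pi e\,\varphi(A))$. By Lemma \ref{le:local} for the
function $\log\varphi$, followed by Lemma \ref{le:det} and \eqref{eq:beta},
$$
\lim_n \frac1n \sh(Y_n) = r\log(\pi e) + \tr(\log G)_{oo} = \sum_{i=0}^d \beta_i \log\det(\pi e G_i).
$$
On the other hand, by Lemma \ref{le:shift},
$$
\sum_{i=0}^d \beta_i\,\sh(\nu_i) = \sum_{i=0}^d \beta_i \log\det(\pi e G_i)
+ t^2 \sum_{i=0}^d \beta_i\,\dE q_i(V_i) + O(t^4).
$$
Lemma \ref{le:entropy} therefore reads $0 \leq t^2\sum_i \beta_i \dE q_i(V_i) + O(t^4)$. Divide by $t^2$, let
$t \to 0$, and use \eqref{eq:limQ}.
\end{proof}

\subsection{End of the proof of Theorem \ref{th:edge}}

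Let $f \in H_0$ be an eigenvector for the eigenvalue $s(A_{|H_0})$, with $\|f\|^2 = n$. Fix $\veps > 0$, take $\delta$
from Proposition \ref{prop:sparse}, and fix an integer $J \geq 2/\veps$ with $4^{-J} \leq \delta$. Since
$$
\sum_{j \geq 0} 2^j \sum_{x : |f(x)| > 2^j} |f(x)| \leq 2\sum_x |f(x)|^2 = 2n,
$$
there is a level $M = 2^j$, with $J \leq j < 2J$, such that $w = f\,\IND(|f| > M)$ satisfies
\begin{equation}\label{eq:level}
M\sum_x |w(x)| \leq \veps n .
\end{equation}
The support of $w$ has at most $n/M^2 \leq \delta n$ points. Let $u = f - w$, let $\bar u$ be its average, viewed as a
constant function, and let $v = u - \bar u$. Then $v \in H_0$ and $|v(x)| \leq 2M \leq 4^J$. Since $A$ preserves
both $H_0$ and the constants,
$$
Q(f) = Q(v) + Q(w) + Q(\bar u) + 2\RE\langle w,(\mu - A)u\rangle .
$$
Set $\kappa = |\mu| + \sum_{i=0}^d \|a_i\|$. The entries of $(\mu - A)u$ have norm at most $\kappa M$, so by
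\eqref{eq:level} the last term is at least $-2\kappa\veps n$. We have $|\bar u| \leq M$, and also
$n|\bar u| \leq \sum_x |w(x)|$ because $f$ has sum zero. Hence $|Q(\bar u)| \leq \kappa n|\bar u|^2 \leq \kappa\veps n$.
Applying Proposition \ref{prop:bounded} to $v$ and Proposition \ref{prop:sparse} to $w$, we obtain
$$
\mu - \limsup_n s(A_{|H_0}) = \liminf_n \frac1n Q(f) \geq -\veps\big(\|G_0^{-1}\| + 3\kappa\big).
$$
Let $\veps \to 0$, and then let $\mu$ decrease to $s(A_\star)$. \qed

\section{First moment estimates on random permutations}
\label{sec:random}

We prove one lemma for each condition in Definition \ref{def:typical}. The three arguments are classical; the first
one gives Nica's asymptotic freeness theorem \cite{Nic}. In this section, $\sigma$ is a tuple of symmetric random
permutations. To {\em reveal} a pair $(x,i)$ is to learn $y = \sigma_i x$, and with it $\sigma_{i^*}y = x$. Given the
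past, an unknown value is uniform among the values which are still possible.

\begin{lemma}\label{le:T1}
For a non-empty reduced word $(i_1,\ldots,i_\ell)$, the expected number of fixed points of
$\sigma_{i_\ell}\cdots\sigma_{i_1}$ is $O(1)$.
\end{lemma}

\begin{proof}
Fix $x_0$ and reveal successively $x_t = \sigma_{i_t}x_{t-1}$. Suppose that $x_0,\ldots,x_{t-1}$ are distinct. Since
the word is reduced, $x_t$ is not yet known, and each of the at least $n - \ell$ unvisited points is a possible value.
So the trajectory repeats a point with probability at most $\ell^2/(n-\ell)$. Sum over $x_0$.
\end{proof}

\begin{lemma}\label{le:T2}
For every $\veps > 0$ there is $\delta > 0$ such that, with probability tending to one,
$\cE(U) \leq (1+\veps)|U|$ for all $U \subset [n]$ with $|U| \leq \delta n$.
\end{lemma}

\begin{proof}
Fix $U$ of size $m \leq n/4$. Reveal the pairs in $U \times [d]$ one at a time, skipping those already known. There
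are at most $dm$ steps, and $\cE(U)$ is the number of steps whose outcome lies in $U$. At each step, at most $2m$ values
are impossible, so the outcome lies in $U$ with conditional probability at most $m/(n-2m) \leq 2m/n$. Take a union
bound over $U$ and over the set of such steps. The probability that some $U$ of size $m$ has $\cE(U) > (1+\veps)m$
is at most
$$
\Big(\frac{en}{m}\Big)^m 2^{dm}\Big(\frac{2m}{n}\Big)^{(1+\veps)m}
= \Big(2^{d+1}e\Big(\frac{2m}{n}\Big)^{\veps}\Big)^m .
$$
If $\delta$ is small, this is at most $2^{-m}$ for all $m \leq \delta n$. It also tends to $0$ for each fixed $m$. By
dominated convergence, the sum over $1 \leq m \leq \delta n$ tends to $0$.
\end{proof}

\begin{lemma}\label{le:T3}
For every $k$, we have $\dE Z_k \leq (n+1)^{k + d(k^2+k)}$.
\end{lemma}

\begin{proof}
Fix a coloring $c$, let $p = L_0(c)$, and let $N \geq (n+1)^{-k}e^{n\sH(p)}$ be the number of its rearrangements, see
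(F3). For a law $\theta$ on $[k]^2$, write $I(\theta) = 2\sH(p) - \sH(\theta)$. Then
\begin{equation}\label{eq:prod}
e^{-n\cB(c)} = e^{-n\sH(p)} \prod_{i=1}^d e^{\frac n2 I(L_i(c))},
\end{equation}
and the factors indexed by $i$ and $i^*$ are equal. Let $\tau,\tau'$ be independent uniform permutations of $[n]$, so
that $c\circ\tau$ and $c\circ\tau'$ are independent uniform rearrangements of $c$.

If $i \ne i^*$, realize $\sigma_i$ as $\tau'\tau^{-1}$. Then $L_i(c)$ is the empirical law of the word
$(c(\tau j),c(\tau' j))_{j \leq n}$, which is uniform among $N^2$ words. By (F3),
$$
\dP(L_i(c) = \theta) \leq e^{n\sH(\theta)}/N^2 \leq (n+1)^{2k}e^{-nI(\theta)} .
$$

If $i = i^*$, realize $\sigma_i$ by matching $\tau(2j-1)$ with $\tau(2j)$. Then $L_i(c)$ is the symmetrization of the
empirical law of the word $(c(\tau(2j-1)),c(\tau(2j)))_{j \leq n/2}$, which is uniform among $N$ words. If this
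symmetrization is $\theta$, then, as $\theta(a,b) = \theta(b,a)$, the word has mass exactly $e^{-n\sH(\theta)/2}$ under
$\theta^{\otimes n/2}$. There are thus at most $e^{n\sH(\theta)/2}$ such words, and
$$
\dP(L_i(c) = \theta) \leq e^{n\sH(\theta)/2}/N \leq (n+1)^{k}e^{-nI(\theta)/2} .
$$

In both cases $L_i(c)$ takes at most $(n+1)^{k^2}$ values. By independence of the orbits $\{i,i^*\}$, the expectation of
the product in \eqref{eq:prod} is at most $(n+1)^{d(k^2+k)}$. Finally, there are at most $(n+1)^k$ possible laws $p$, so
(F3) gives $\sum_c e^{-n\sH(L_0(c))} \leq (n+1)^k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:typical}]
Enumerate the following countably many conditions on a symmetric tuple on $[n]$: for each non-empty reduced word, that
it has at most $\sqrt n$ fixed points; for each $\veps \in \{1,1/2,1/3,\ldots\}$, the conclusion of Lemma \ref{le:T2};
for each $k$, that $Z_k \leq e^{\sqrt n}$. By the three lemmas and Markov's inequality, each condition holds with
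probability tending to one. Since $\limsup_n \dP(\Omega_n) > 0$, we can choose $n_1 < n_2 < \cdots$ and tuples
$\sigma^{(n_j)} \in \Omega_{n_j}$ which satisfy the first $j$ conditions. This sequence is typical.
\end{proof}

\section{Linearization and proof of Theorem \ref{th:strong}}
\label{sec:lin}

The {\em degree} of a polynomial is the largest word length of an element of its support. The self-adjoint polynomials
of degree at most one are exactly the $a_0 o + \sum_i a_i g_i$ satisfying \eqref{eq:sym}. So Theorem \ref{th:edge} is
the inequality \eqref{eq:upper} in degree one. The passage to higher degree is due to Pisier \cite{Pis}. We include an
elementary proof, by a halving argument in the manner of \cite{Leh,BC23}.

\begin{lemma}\label{le:lin}
If a sequence satisfies \eqref{eq:upper} for all self-adjoint polynomials of degree at most one, with coefficients of
any size, then it satisfies \eqref{eq:upper} for all self-adjoint polynomials.
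\end{lemma}

\begin{proof}
It is enough to pass from degree $\ell$ to degree $2\ell$. Let $P$ be self-adjoint of degree at most $2\ell$, with
coefficients in $M_r(\dC)$. Let $B$ be the ball of radius $\ell$ around $o$, and let $W$ be the block column with entries
$I_r\, g$, $g \in B$. Every element of length at most $2\ell$ is of the form $g^{-1}h$ with $g,h \in B$, so $P = W^*CW$ for
some $C \in M_{r|B|}(\dC)$. Replacing $C$ by $(C+C^*)/2$, we may assume that $C$ is Hermitian. Set
$$
R = (C + \|C\|)^{1/2}\,W, \qquad P' = \begin{pmatrix} 0 & R \\ R^* & 0 \end{pmatrix}.
$$
Then $P'$ is self-adjoint of degree at most $\ell$. Since $W^*W = |B|$, we have $R^*R = P + \|C\|\,|B|$. Hence, in every
unitary representation $\rho$,
$$
s(\rho(P')) = \|\rho(R)\| \geq 0 \qquad\hbox{and}\qquad s(\rho(P)) = s(\rho(P'))^2 - \|C\|\,|B| .
$$
Thus \eqref{eq:upper} for $P'$ implies \eqref{eq:upper} for $P$.
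\end{proof}

\begin{proof}[Proof of Theorem \ref{th:strong}]
By Proposition \ref{prop:typical}, we may work along a typical sequence. We have $\tr\rho_n(o) = n-1$. For $g \ne o$,
$\tr\rho_n(g) + 1$ is the number of fixed points of a non-empty reduced word, which is $o(n)$. This proves the
convergence of traces.

Let $P$ have coefficients in $M_r(\dC)$ and set $T = P^*P$. Inequality \eqref{eq:upper} for $T$ gives
$\limsup_n \|\rho_n(P)\| \leq \|\lambda(P)\|$. Conversely, for every integer $k \geq 1$,
$$
\|\rho_n(P)\|^{2k} \geq \frac{1}{rn}\tr\rho_n(T^k) \to \frac1r \tr\lambda(T^k)_{oo}.
$$
The limit is the $k$-th moment of a probability measure whose support, by \eqref{eq:faithful}, is the whole spectrum of
$\lambda(T)$. Its $2k$-th root therefore tends to $\|\lambda(P)\|$ as $k \to \infty$, and
$\liminf_n \|\rho_n(P)\| \geq \|\lambda(P)\|$.
\end{proof}

\end{document}
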